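\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\title[Quantitative Oppenheim with exponent $10/11$]{A quantitative Oppenheim theorem with exponent $10/11$ for generic ternary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

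\begin{document}

\begin{abstract}
For almost every indefinite ternary quadratic form, we show that the values at integer vectors of norm at most $k$ are $k^{-10/11+\epsilon}$-dense in every bounded interval, and $k^{-1/4}$-dense in $[-k^{2-\epsilon},k^{2-\epsilon}]$. This improves a theorem of Ghosh and Kelmer, which gives the exponent $1/2$ in bounded intervals. The expected exponent is $1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a nondegenerate indefinite ternary quadratic form, not proportional to a rational form. Margulis \cite{Margulis} proved Oppenheim's conjecture that $Q(\Z^3)$ is dense in $\R$. To quantify this, one asks for which sequences $N(k)\geq 1$ and $0<\delta(k)\leq 1$ the inequality
\begin{equation}\label{e:main}
\sup_{|\xi|\leq N(k)}\ \min_{n\in\Z^3,\ \|n\|\leq k}|Q(n)-\xi|\leq \delta(k)
\end{equation}
holds for all large $k$. Under Diophantine conditions on $Q$, logarithmic rates were obtained by Lindenstrauss and Margulis \cite{LM}, and polynomial rates with a small exponent by Lindenstrauss, Mohammadi, Wang and Yang \cite{LMWY}.

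More is known for generic forms. Almost every $Q$ has only $O(k)$ values in $[-1,1]$ with $\|n\|\leq k$ (see \cite{EMM}), so \eqref{e:main} forces $\delta(k)\gg k^{-1}$. A single target $\xi$, fixed before $Q$ is chosen, can be approximated to within $k^{-1+\epsilon}$ \cite{GGN,KY}. For all targets at once, Bourgain \cite{Bourgain} treated generic diagonal forms and showed, on the Lindel\"of hypothesis, that \eqref{e:main} holds if
\begin{equation}\label{e:old}
\frac{N(k)}{k^{\eta}\delta(k)^2}\to 0\quad\text{for some }\eta<1.
\end{equation}
Ghosh and Kelmer \cite{GK} proved \eqref{e:main} unconditionally for almost every ternary form, assuming \eqref{e:old} and $N(k)^{3/2}/(k^\eta\delta(k))\to 0$. Kelmer and Yu \cite{KY} removed the second assumption when $N(k)$ is a power of $k$, and extended the result to more variables and higher degrees. For bounded targets these results stop at $\delta(k)=k^{-1/2+\epsilon}$, and Kelmer and Yu asked whether the loss of half the exponent is an artifact of the proof.

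In this note we recover most of this loss, and allow targets almost as large as the largest values of the form.

\begin{thm}\label{t:main}
Almost every indefinite ternary quadratic form $Q$ has the following property. Let $N(k)\geq 1$ and $0<\delta(k)\leq 1$, and suppose that for some $\eta<1$ either
\begin{equation}\tag{A}\label{e:A}
\frac{N(k)}{k^{10\eta}\delta(k)^{11}}\to 0\quad\text{and}\quad \frac{N(k)^2}{k^{2\eta}\delta(k)}\to 0,
\end{equation}
or
\begin{equation}\tag{B}\label{e:B}
\frac{N(k)}{k^{3\eta}\delta(k)^{4}}\to 0\quad\text{and}\quad \frac{N(k)}{k^{2\eta}}\to 0.
\end{equation}
Then \eqref{e:main} holds for all sufficiently large $k$.
\end{thm}

\begin{rem}
Condition \eqref{e:old} alone implies \eqref{e:A}. If $N(k)\ll k^a$, the theorem allows $\delta(k)=k^{-\kappa}$ for every
\[
\kappa<\begin{cases}(10-a)/11, & 0\leq a\leq 4/7,\\ 2-2a, & 4/7\leq a\leq 5/7,\\ (3-a)/4, & 5/7\leq a<2,\end{cases}
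\]
whereas \eqref{e:old} requires $\kappa<(1-a)/2$ and $a<1$ when $N(k)=k^a$. Since $Q(n)\ll k^2$, the range of $a$ is optimal apart from its endpoint.
\end{rem}

\begin{rem}
One expects every $\kappa<1$ to be admissible, and we do not prove this. The exponent $10/11$ comes from a moment of order $20$. This is the critical exponent of the decoupling inequality we use, so the argument gains nothing from higher moments.
\end{rem}

The earlier proofs rest on second moments, through the mean ergodic theorem in \cite{GK} and through Rogers' formula in \cite{AM,KY}. They bound by about $V^{-1}$ the probability of missing an interval that should contain $V$ values. We replace this by $V^{-10}$, plus terms that account for clusters of lattice points. The main tool is the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}, which applies because quadratic forms restrict to quartic polynomials on the conic $Q=0$. This geometry is also used in \cite{LMWY}, through the projection theorem of Gan, Guo and Wang \cite{GGW}. We iterate decoupling on the space of lattices while keeping track of the number of lattice points involved. That idea is adapted from the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}; see \cite{CLPY} for the moment curve. The reduction from a cone to a curve by a thin radial cutoff follows Pramanik and Seeger \cite{PS}.

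\section{Setup}

Throughout, $d\in\{2,4\}$ and $s=d(d+1)/2$. The case $d=4$, $s=10$ leads to \eqref{e:A}, and the case $d=2$, $s=3$ leads to \eqref{e:B}. We fix $A,b\geq 2$, and $K$ denotes an integer that is sufficiently large in terms of $A$ and $b$. Implied constants may depend on $A$ and $b$, but never on $K$.

We write $e(t)=e^{2\pi i t}$ and $\hat f(t)=\int f(y)e(-t\cdot y)dy$. Let $\omega(y)=\max\{0,1-|y|\}$, and fix a smooth even function $\phi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$.

\subsection{Space of forms}
Let $G=\GL_3^+(\R)$ act on row vectors, let $\Gamma=\SL_3(\Z)$, and put
\[
Q_0(x,y,z)=xz-y^2,\qquad Q_0^g(v)=Q_0(vg).
\]
The map $g\mapsto Q_0^g$ is a submersion from $G$ onto the forms of signature $(1,2)$. The property in Theorem \ref{t:main} is unchanged when $Q$ is multiplied by a nonzero constant. It therefore suffices to prove it for $Q_0^g$ for almost every $g\in G$. This gives the theorem both for Lebesgue measure on the coefficients and for the measure on determinant one forms used in \cite{GK}.

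Let $X=\Gamma\backslash G$ be the space of all lattices $\Lambda=\Z^3g$ in $\R^3$. We write $|\Lambda|$ for the covolume of $\Lambda$ and $\Lambda_\pr$ for its set of primitive vectors. Let $\mu$ be the product of the invariant probability measure on unimodular lattices and $d|\Lambda|/|\Lambda|$. This measure is invariant under all of $G$, and is finite on
\[
X(b)=\{\Lambda\in X: b^{-1}\leq |\Lambda|\leq b\}.
\]

\subsection{Symmetries and perturbations}
On the half space $x>0$ we use the coordinates $(x,\sigma,q)$, where $\sigma=y/x$ and $q=Q_0(v)$. Thus $v=(x,\sigma x,\sigma^2x+q/x)$, and Lebesgue measure is $dx\,d\sigma\,dq$. For $r>0$ and $a\in\R$ define $h_{r,a}\in\SL_3(\R)$ by
\[
(x,y,z)h_{r,a}=\big(x/r,\ y-ax,\ r(z-2ay+a^2x)\big).
\]
It preserves $Q_0$ and acts by $(x,\sigma,q)\mapsto(x/r,\,r(\sigma-a),\,q)$.

We also need maps that change the form slightly. Let $\gamma(\sigma)=(\sigma,\ldots,\sigma^d)$ and
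\[
P(v)=(xy,y^2)\quad\text{if }d=2,\qquad P(v)=(xy,y^2,yz,z^2)\quad\text{if }d=4.
\]
For $|\sigma|\leq 2$ we have
\begin{equation}\label{e:curve}
x^{-2}P(v)=\begin{cases}\gamma(\sigma) & \text{if } d=2,\\ \gamma(\sigma)+O(|q|/x^2) & \text{if } d=4\text{ and }|q|\leq x^2.\end{cases}
\end{equation}
For $R>0$ let $S(R)$ be the set where $R/2\leq x\leq 2R$ and $|\sigma|\leq 2$, with the further condition $|q|\leq R^2$ when $d=4$.

\begin{lem}\label{l:perturb}
There are an absolute constant $c_0\geq1$ and a smooth map $u\mapsto g(u)\in G$, defined near $0\in\R^d$, such that $g(0)=I$ and
\[
Q_0(vg(u))=Q_0(v)+P(v)\cdot u,
\]
with the following property. If $v$ or $vg(u)$ lies in $S(R)$, then each of $x/R$, $\sigma$ and $q/R^2$ differs by at most $c_0|u|$ between these two vectors.
\end{lem}

\begin{proof}
For $d=4$, compose $u\mapsto Q_0+P\cdot u$ with a smooth local section of $g\mapsto Q_0^g$ through the identity. Vectors in $S(R)$ have norm $O(R)$. Hence $v$ and $vg(u)$ both have norm $O(R)$ and differ by $O(R|u|)$, which gives the claim. For $d=2$, take
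\[
(x,y,z)g(u)=(x,\ \sqrt{1-u_2}\,y,\ z+u_1y).
\]
Here $x$ is unchanged, $y=O(R)$ changes by $O(R|u|)$, and $P(v)=O(R^2)$.
\end{proof}

\subsection{Decoupling}
For integers $|j|<K$ let $\gamma_j$ be the arc $\{\gamma(\sigma):|\sigma-j/K|\leq 3/K\}$. We use the following form of the theorem of Bourgain, Demeter and Guth \cite{BDG}. For the formulation in terms of Fourier supports, see \cite[Theorem 1.2]{GLYZ} and its extension to dilated boxes in Section 3 of that paper.

\begin{thm}\label{t:dec}
Let $\epsilon>0$ and $C'\geq1$. If $f_j$, $|j|<K$, are Schwartz functions on $\R^d$ and $\hat f_j$ is supported within distance $C'K^{-d}$ of $\gamma_j$, then
\[
\Big\|\sum_j f_j\Big\|_{2s}\ll_{\epsilon,C'}K^\epsilon\Big(\sum_j\|f_j\|_{2s}^2\Big)^{1/2}.
\]
\end{thm}

We need a local version that records the number of terms.

\begin{lem}\label{l:local}
There is a probability measure $\nu$ on $\{u\in\R^d:|u|\leq K^5\}$, depending only on $K$ and $d$, with the following property. Let $\cV_j$, $|j|<K$, be finite sets of sizes $m_j$, with $m=\sum_j m_j\geq 1$. Let $|\tau|\leq K^{-5}$ and
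\[
f_j(u)=\sum_{v\in\cV_j}a_{j,v}\,\phi(y_v+\tau\lambda_v\cdot u)\,e(\lambda_v\cdot u),
\]
where $|a_{j,v}|\leq 1$, $y_v\in\R$, and $\lambda_v$ is within $C'K^{-4}$ of $\gamma_j$ for $v\in\cV_j$. Then for all $\epsilon,B>0$,
\[
m^{1-s}\int\Big|\sum_jf_j\Big|^{2s}d\nu\ \ll_{\epsilon,B,C'}\ K^\epsilon\sum_{j:\,m_j\neq0}m_j^{1-s}\int|f_j|^{2s}d\nu+K^{-B}m^{s+1}.
\]
\end{lem}

\begin{proof}
Fix a nonzero Schwartz function $\theta$ on $\R^d$ with $\hat\theta$ supported in the unit ball. Let $\tilde\nu$ be the probability measure proportional to $|\theta(u/K^4)|^{2s}du$, and let $\nu$ be its normalized restriction to $|u|\leq K^5$. The discarded mass is $O_B(K^{-B})$ for every $B$.

Define $\tilde f_j$ by replacing $\phi(y)$ with $\int_{-K}^K\hat\phi(t)e(ty)dt$. Then $\tilde f_j=f_j+O_B(K^{-B}m_j)$ uniformly, for every $B$. The frequencies of $\tilde f_j$ are $(1+t\tau)\lambda_v$ with $|t\tau|\leq K^{-4}$. So the Schwartz function $\theta(u/K^4)\tilde f_j(u)$ has Fourier transform supported within $O_{C'}(K^{-4})$ of $\gamma_j$, and Theorem \ref{t:dec} gives
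\[
\Big\|\sum_j\tilde f_j\Big\|_{L^{2s}(\tilde\nu)}\ll K^{\epsilon/2s}\Big(\sum_j\|\tilde f_j\|^2_{L^{2s}(\tilde\nu)}\Big)^{1/2}.
\]
Since $|f_j|\leq m_j$, we may remove all the tildes at the cost of adding $O_B(K^{-B}m)$ on the right. Now raise to the power $2s$ and apply H\"older's inequality in the form
\[
\Big(\sum_j\alpha_j^2\Big)^s\leq m^{s-1}\sum_{j:\,m_j\neq 0} m_j^{1-s}\alpha_j^{2s},\qquad \alpha_j=\|f_j\|_{L^{2s}(\nu)}.\qedhere
\]
\end{proof}

\subsection{Unfolding}
Let $\mathbb E$ and $\Var$ denote mean and variance over the lattices of a fixed covolume. We use the following formulas of Siegel \cite{Siegel} and Rogers \cite{Rogers}. If $f$ is real, bounded and compactly supported in $x>0$, then
\begin{equation}\label{e:rogers}
\mathbb E\sum_{v\in\Lambda_\pr}f(v)=\frac{\int f}{\zeta(3)|\Lambda|},\qquad \Var\sum_{v\in\Lambda_\pr}f(v)=\frac{\int f^2}{\zeta(3)|\Lambda|}.
\end{equation}
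For measurable $f\geq 0$ on $(\R^3)^2$, with $\sum^*$ denoting a sum over linearly independent vectors of $\Lambda$,
\begin{equation}\label{e:pairs}
\mathbb E\sideset{}{^*}\sum_{v,v'}f(v,v')=|\Lambda|^{-2}\int f.
\end{equation}

Averaging over the covolume gives a similar bound for triples. For measurable $f\geq0$ on $(\R^3)^3$,
\begin{equation}\label{e:triples}
\int_{X(b)}\sideset{}{^*}\sum_{v,v',v''}f(v,v',v'')\,d\mu\ll\int f.
\end{equation}
To see this, note that the positively oriented triples in $\Z^3g$ are the rows of the matrices $Eg$, with $E$ integral and $\det E>0$. The number of cosets $E\Gamma$ of determinant $m$ is $a(m)=\sum_{m_1m_2m_3=m}m_2m_3^2$, and $\sum_{m\leq T}a(m)\ll T^3$. Haar measure on $G$ is proportional to $(\det Y)^{-3}dY$. By unfolding, these triples contribute at most a constant times
\[
\int_G f(Y)(\det Y)^{-3}\sum_{m\leq b\det Y}a(m)\,dY\ll\int f.
\]
The other orientation is handled by exchanging two rows.

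\subsection{Shrinking targets}
For $R,D>0$ and $\xi\in\R$ let
\[
\Omega=\{v: R/2\leq x\leq 2R,\ |\sigma|\leq 2,\ |q-\xi|\leq D\},
\]
a set of volume $12DR$. The next lemma limits how often $\Omega$ contains many lattice points.

\begin{lem}\label{l:cluster}
Let $M(\Lambda)=\#(\Lambda_\pr\cap\Omega)$, let $V\geq 1$, and put $\cL=\log(2+V+DR+|\xi|/D)$. Then
\[
\int_{X(b)}\min\{M,V\}^{s+1}d\mu\ll DR+V^{s-2}D^3\Big(R^3+\frac{R\cL^4}{\sqrt{|\xi|+D}}\Big).
\]
\end{lem}

\begin{proof}
By \eqref{e:rogers}, lattices with $M\leq 2$ contribute $O(DR)$. If $M\geq 3$, then $\min\{M,V\}^{s+1}$ is at most a constant times $V^{s-2}$ times the number of triples of distinct points of $\Lambda_\pr\cap\Omega$. By \eqref{e:triples}, the linearly independent triples contribute $O(V^{s-2}D^3R^3)$.

Distinct primitive vectors in $x>0$ are not parallel. So, after reordering, a dependent triple satisfies
\begin{equation}\label{e:relation}
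n_3v''=n_1v+n_2v',\qquad \gcd(n_1,n_2,n_3)=1,\quad 1\leq |n_1|,|n_2|\leq n_3.
\end{equation}

We first discard the lattices having such a triple with $n_3>U:=2+V^{s+1}DR$. For this triple, $\Z v+\Z v'$ has some index $m>U$ in $\Lambda\cap(\R v+\R v')$. A pair of index $m$ is obtained from an independent pair of lattice vectors by applying one of $\sum_{l\mid m}l$ fixed integral $2\times2$ matrices of determinant $m$. By \eqref{e:pairs}, the discarded set has measure
\[
\ll\vol(\Omega)^2\sum_{m>U}m^{-3}\sum_{l\mid m}l\ll (DR)^2/U.
\]
Its contribution to the integral is therefore $O(DR)$.

Now fix $n_1,n_2,n_3$ as in \eqref{e:relation}, and put $\alpha=n_1/n_3$ and $\beta=n_2/n_3$. The group $\{(k_1,k_2)\in\Z^2:n_3\mid n_1k_1+n_2k_2\}$ has index $n_3$. So the pairs $v,v'\in\Lambda$ with $\alpha v+\beta v'\in\Lambda$ are the images of all pairs of lattice vectors under one $2\times 2$ matrix of determinant $n_3$. By \eqref{e:pairs}, the integral over $X(b)$ of the number of triples satisfying \eqref{e:relation} is
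\begin{equation}\label{e:dep}
\ll n_3^{-3}\vol\{(v,v')\in\Omega^2:\alpha v+\beta v'\in\Omega\}.
\end{equation}

Let $v,v'$ have coordinates $(x,\sigma,q)$ and $(x',\sigma',q')$, and let $r=x'/x\in[\frac14,4]$. Then
\[
Q_0(\alpha v+\beta v')=\alpha^2q+\beta^2q'+\alpha\beta\big(rx^2(\sigma-\sigma')^2+qr+q'/r\big).
\]
Fix $v$ and $q'\neq0$, and put $H=D/|\alpha\beta|\geq D$. The condition in \eqref{e:dep} implies
\[
|rx^2(\sigma-\sigma')^2+p(r)|\leq H,
\]
where $p(r)$ is $qr+q'/r$ plus a constant. For each $r$, this restricts $\sigma'$ to a set of measure $O\big(HR^{-1}(H+|p(r)|)^{-1/2}\big)$. Since $|p''|\gg|q'|$, the set of $r$ with $|p(r)|\leq T$ has measure $O(\min\{1,\sqrt{T/|q'|}\})$. Summing over $T=2^iH$, $i\geq0$, we get
\[
\int_{1/4}^4\frac{dr}{\sqrt{H+|p(r)|}}\ll\frac{\log(2+|q'|/H)}{\sqrt{|q'|}}\ll\frac{\cL}{\sqrt{|q'|}}.
\]
So $(x',\sigma')$ lies in a set of area $O(H\cL|q'|^{-1/2})$. Integrating over $|q'-\xi|\leq D$ and $v\in\Omega$ shows that \eqref{e:dep} is
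\[
\ll\frac{1}{|n_1n_2|n_3}\cdot\frac{D^3R\cL}{\sqrt{|\xi|+D}}.
\]
The sum of the first factor over $1\leq |n_1|,|n_2|\leq n_3\leq U$ is $O(\cL^3)$, and the lemma follows.
\end{proof}

We will count lattice points with the weight
\[
w_R(v)=\omega\big(K^4(x/R-1)\big)\,\omega(\sigma),
\]
taken to be zero for $x\leq 0$. The function $\omega$ is linear between consecutive points of $K^{-1}\Z$, so $\omega(\sigma)=\sum_{|j|<K}\omega(j/K)\omega(K\sigma-j)$. With $h_j=h_{K,j/K}$ this gives
\begin{equation}\label{e:refine}
w_R(v)=\sum_{|j|<K}\omega(j/K)\,w_{R/K}(vh_j).
\end{equation}
Define a locally finite measure $W_\Lambda$ on $\R$ and a density $\rho=\rho(\Lambda)$ by
\[
W_\Lambda(I)=\sum_{v\in\Lambda_\pr,\ Q_0(v)\in I}w_R(v),\qquad \rho=\frac{R}{\zeta(3)K^4|\Lambda|}.
\]
By \eqref{e:rogers}, $W_\Lambda(I)$ has mean $\rho|I|$ and variance at most $\rho|I|$.

\section{Proofs}

We deduce Theorem \ref{t:main} from the following bound on the measure of the lattices whose values fail to equidistribute at scale $\delta$. Intervals of prescribed length are taken closed on the left and open on the right. Put
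\[
\cE_4=\frac{N}{R^{10}\delta^{11}}+\frac{N^2}{R^2\delta},\qquad \cE_2=\frac{N}{R^3\delta^4}+\frac{N}{R^2}.
\]

\begin{prop}\label{p:equi}
Let $1\leq R,N\leq K^{A-1}$ and $R^{-1}\leq\delta\leq1$. There is a set $\cC\subseteq X(b)$ with
\[
\mu(\cC)\ll K^{300}(R^{-1}+\cE_d)
\]
such that $W_\Lambda(I)=(1+O(K^{-1}))\rho\delta$ for all $\Lambda\in X(b)\setminus\cC$ and all intervals $I\subseteq[-N,N]$ of length $\delta$.
\end{prop}

The proof passes from long intervals to shorter ones. Each step uses a moment bound for an exponential sum over the values in a window, restricted to the lattices for which that window does not contain too many values.

Let $C=2+4Ac_0$. For $R,D>0$ and $\xi,t\in\R$ define
\[
F_{\xi,t}(\Lambda)=\sum_{v\in\Lambda_\pr}w_R(v)\,\phi\Big(\frac{Q_0(v)-\xi}{D}\Big)e(tQ_0(v)),
\]
and let $M_\xi(\Lambda)$ be the number of $v\in\Lambda_\pr$ with
\begin{equation}\label{e:region}
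|x/R-1|\leq CK^{-4},\qquad|\sigma|\leq 2,\qquad|q-\xi|\leq CD.
\end{equation}
Put $L=\sqrt D$ if $d=2$, and $L=\sqrt{|\xi|+D}$ if $d=4$.

\begin{prop}\label{p:moment}
Suppose that $R,D,D^{-1},|\xi|\leq K^A$, that $V:=DR\geq1$, and that $|t|\geq K^5/D$. Then
\[
\int_{X(b)\cap\{M_\xi\leq V\}}|F_{\xi,t}|^{2s}d\mu\ll K^8V^{2s}\Big(\frac1{V^s}+\frac{L^2}{R^2}+\frac{1}{R^2\sqrt{|\xi|+D}}\Big).
\]
\end{prop}

\begin{proof}
Let $R_i=R/K^i$, and let $\ell\geq0$ be the least integer with $R_\ell<K^3L$. Then $\ell\leq 2A$, so $C_i:=C-2c_0i\geq2$ for $0\leq i\leq\ell$. Let $\Omega_i$ be the region \eqref{e:region} with $R_i,C_i$ in place of $R,C$, and let $M_i(\Lambda)=\#(\Lambda_\pr\cap\Omega_i)$. Let $F_i$ be $F_{\xi,t}$ with $R_i$ in place of $R$. Note that $|F_i|\leq M_i$. Define
\[
\Psi_i(\Lambda)=\begin{cases}|F_i(\Lambda)|^{2s}M_i(\Lambda)^{1-s}&\text{if }\Lambda\in X(2^ib)\text{ and }1\leq M_i(\Lambda)\leq V,\\ 0&\text{otherwise},\end{cases}
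\]
and $J_i=\int_X\Psi_i\,d\mu$. The integral to be estimated is at most $V^{s-1}J_0$.

Lemma \ref{l:cluster}, applied with $R_i$, $CD$ and $2^\ell b$, gives
\begin{equation}\label{e:Bi}
\int_{X(2^\ell b)}\min\{M_i,V\}^{s+1}d\mu\ll\cB_i:=DR_i+V^{s-2}D^3\Big(R_i^3+\frac{KR_i}{\sqrt{|\xi|+D}}\Big).
\end{equation}
In particular $J_\ell\ll\cB_\ell$. We claim that
\begin{equation}\label{e:step}
J_i\ll K^{1+1/A}J_{i+1}+\cB_\ell\qquad(0\leq i<\ell).
\end{equation}
As there are at most $2A$ steps, the claim gives
\[
J_0\ll K^{\ell+2}\cB_\ell=K^2\frac{R}{R_\ell}\cB_\ell\ll K^8\Big(V+\frac{V^{s+1}}{R^2}\Big(L^2+\frac1{\sqrt{|\xi|+D}}\Big)\Big),
\]
which proves the proposition.

To prove \eqref{e:step}, fix $i<\ell$. Then $R_i\geq K^3L$ and $R_\ell\geq K^2L$. When $d=4$, every vector in $\Omega_i$ has $|q|\leq CL^2\leq CK^{-6}R_i^2$. Thus $\Omega_i\subseteq S(R_i)$ for both values of $d$. In what follows $u$ ranges over the ball $|u|\leq K^5$ in $\R^d$, and
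\[
g_u=g\big(u/(tR_i^2)\big).
\]
The argument of $g$ has norm at most $D/R_i^2\leq K^{-6}$. By Lemma \ref{l:perturb}, if $v$ or $vg_u$ lies in $\Omega_i$, then passing from one to the other changes $x/R_i$ and $\sigma$ by at most $c_0D/R_i^2\leq K^{-4}$, and changes $q$ by at most $c_0D$.

Fix a lattice $\Lambda$ such that $\Psi_i(\Lambda g_{u_0})\neq0$ for some $u_0$. Since $\det g_u$ is close to $1$, the lattice $\Lambda$ and all the lattices $\Lambda g_uh_j$ lie in $X(2^{i+1}b)$. For $|j|<K$ let
\[
\cV_j=\{v\in\Lambda_\pr: vg_uh_j\in\Omega_{i+1}\text{ for some }u\},\qquad m_j=\#\cV_j,\qquad m=\sum_jm_j.
\]
If $vg_uh_j\in\Omega_{i+1}$, then the coordinates of $vg_u$ satisfy
\[
|x/R_i-1|\leq C_{i+1}K^{-4},\qquad|\sigma-j/K|\leq2/K,\qquad|q-\xi|\leq C_{i+1}D.
\]
We apply the bounds of the previous paragraph twice, using $C_i=C_{i+1}+2c_0$. They show that each $v\in\cV_j$ has $|\sigma-j/K|\leq 3/K$, and that $vg_u\in\Omega_i$ for \emph{every} $u$. In particular no vector belongs to more than seven of the sets $\cV_j$, and for every $u$,
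\[
M_{i+1}(\Lambda g_uh_j)\leq m_j\leq M_i(\Lambda g_u),\qquad m\leq 7M_i(\Lambda g_u).
\]
Taking $u=u_0$ and $u=0$ gives $m_j\leq V$ and
\begin{equation}\label{e:m}
m\leq 7\min\{M_i(\Lambda),V\}.
\end{equation}
Also $m\geq 1$, by \eqref{e:refine} and $F_i(\Lambda g_{u_0})\neq0$. It follows from these bounds and \eqref{e:refine} that, for every $u$,
\begin{equation}\label{e:upper}
\Psi_i(\Lambda g_u)\ll m^{1-s}\Big|\sum_j\omega(j/K)F_{i+1}(\Lambda g_uh_j)\Big|^{2s},
\end{equation}
and that, when $m_j\neq0$,
\begin{equation}\label{e:lower}
m_j^{1-s}|F_{i+1}(\Lambda g_uh_j)|^{2s}\leq\Psi_{i+1}(\Lambda g_uh_j).
\end{equation}

For $v\in\cV_j$ put $\lambda_v=P(v)/R_i^2$. By \eqref{e:curve}, this point is within $O(K^{-4})$ of $\gamma_j$. We have the exact identity
\[
Q_0(vg_uh_j)=Q_0(v)+\lambda_v\cdot u/t.
\]
The weight $w_{R_{i+1}}(vh_j)=\omega(K^4(x/R_i-1))\omega(K\sigma-j)$ changes by $O(\kappa)$ when $v$ is replaced by $vg_u$, where
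\[
\kappa=K^4D/R_i^2\leq(R_\ell/R_i)^2.
\]
Hence $F_{i+1}(\Lambda g_uh_j)=f_j(u)+O(\kappa m_j)$, with
\[
f_j(u)=\sum_{v\in\cV_j}w_{R_{i+1}}(vh_j)\,e(tQ_0(v))\,\phi\Big(\frac{Q_0(v)-\xi}{D}+\frac{\lambda_v\cdot u}{tD}\Big)e(\lambda_v\cdot u).
\]
Apply Lemma \ref{l:local} to the functions $\omega(j/K)f_j$, with $\tau=1/(tD)$, $\epsilon=1/A$ and $B=6A$. Together with \eqref{e:upper} and \eqref{e:lower}, it gives
\[
\int\Psi_i(\Lambda g_u)d\nu(u)\ll K^{1/A}\sum_j\int\Psi_{i+1}(\Lambda g_uh_j)d\nu(u)+(K\kappa^{2s}+K^{-6A})m^{s+1}.
\]
Since $K\leq R_i/R_\ell\leq K^{2A}$, we see from \eqref{e:m} that the last term is
\[
\ll(R_\ell/R_i)^3\min\{M_i(\Lambda),V\}^{s+1}\,\mathbf 1_{X(2^\ell b)}(\Lambda).
\]

With the last term written in this way, the inequality holds for every $\Lambda\in X$, because its left side vanishes when there is no $u_0$ as above. We integrate it over $X$. By the $G$-invariance of $\mu$ and \eqref{e:Bi},
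\[
J_i\ll K^{1+1/A}J_{i+1}+(R_\ell/R_i)^3\cB_i.
\]
Finally $(R_\ell/R_i)^3\cB_i\leq\cB_\ell$, which proves \eqref{e:step}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:equi}]
Let $n\geq0$ be the least integer with $\delta K^n\geq K^{-7}\sqrt N$, so that $n\leq 2A$. For $0\leq i\leq n$ put
\[
\Delta_i=\delta K^{n-i},\qquad N_i=\big(1+(C+2)(n-i)\big)N.
\]
Then $\Delta_0\leq N$, and $\Delta_0<K^{-6}\sqrt N$ if $n\geq1$. Let $c\geq 3$ be a large absolute constant. We may assume that $c^{n+1}\leq K$. Call $\Lambda$ \emph{$i$-regular} if
\[
\big|W_\Lambda(I)-\rho|I|\big|\leq c^{i+1}K^{-1}\rho|I|
\]
for all intervals $I\subseteq[-N_i,N_i]$ of length $\Delta_i$. We will construct sets $\cC_i\subseteq X(b)$, of measure $O(K^{300}(R^{-1}+\cE_d))$, such that every lattice in $X(b)\setminus\cC_i$ is $i$-regular. Then $\cC=\cC_n$ has the required properties.

For $i=0$, cover $[-N_0,N_0]$ by $O(NK/\Delta_0)$ consecutive intervals $J$ of length $\Delta_0/K$. Let $\cC_0$ be the set where $|W_\Lambda(J)-\rho|J||>\rho|J|/K$ for at least one of them. Since $\rho\asymp RK^{-4}$ on $X(b)$, Chebyshev's inequality gives
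\[
\mu(\cC_0)\ll\frac{NK}{\Delta_0}\cdot\frac{K^7}{R\Delta_0}\ll\frac{K^{22}}R.
\]
An interval of length $\Delta_0$ in $[-N_0,N_0]$ contains at least $K-1$ of the intervals $J$ and meets at most $K+1$. So lattices outside $\cC_0$ are $0$-regular.

Suppose that $\cC_i$ has been constructed and $i<n$. Write
\[
\Delta=\Delta_i,\qquad D=K^6\Delta,\qquad V=DR,
\]
so that $\delta\leq D\leq\sqrt N$. Let $\Xi$ be the set of $\xi\in D\Z$ with $|\xi|\leq N_{i+1}+D$. For $\xi\in\Xi$ put
\[
T_\xi(\Lambda)=\int_{|t|\geq K^5/D}\min\Big\{\Delta,\frac{K^2}{\Delta t^2}\Big\}|F_{\xi,t}(\Lambda)|\,dt.
\]
Let $\cH$ be the set of $h_{r,a}$ with
\[
r\in1+\tfrac12K^{-4}\Z,\quad|r-1|\leq(C+1)K^{-4},\qquad a\in\tfrac12\Z,\quad|a|\leq2.
\]
It has $O(1)$ elements and contains the identity. Define
\[
\cC_{i+1}=\bigcup_{h\in\cH}\cC_ih^{-1}\ \cup\ \bigcup_{\xi\in\Xi}\big\{\Lambda\in X(b):M_\xi(\Lambda)\leq V,\ T_\xi(\Lambda)>\rho\Delta K^{-2}\big\}.
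\]

\emph{The measure of $\cC_{i+1}$.} The first union has measure $O(\mu(\cC_i))$. The weight in $T_\xi$ has integral at most $4K$, and $\rho\Delta K^{-2}\asymp VK^{-12}$. By Proposition \ref{p:moment} and the inequalities of Minkowski and Markov, the second union has measure
\begin{align*}
&\ll K^{26s+8}\sum_{\xi\in\Xi}\Big(\frac1{V^s}+\frac{L^2}{R^2}+\frac1{R^2\sqrt{|\xi|+D}}\Big)\\
&\ll K^{268}\Big(\frac{N}{R^sD^{s+1}}+\frac{N\max_{\xi}L^2}{R^2D}+\frac{\sqrt N}{R^2D}\Big).
\end{align*}
If $d=4$, then $L^2\ll N$ and the last bracket is $O(\cE_4)$. If $d=2$, then $L^2=D$, the first two terms sum to at most $\cE_2$, and
\[
\frac{\sqrt N}{R^2D}\leq\Big(\frac N{R^3\delta^4}\Big)^{1/4}\Big(\frac N{R^2}\Big)^{1/4}\Big(\frac1R\Big)^{1/2}\leq\cE_2+\frac1R.
\]
Since $n\leq2A$, the measure bound persists through all the steps.

\emph{The windows are not crowded.} Let $\Lambda\in X(b)\setminus\cC_{i+1}$ and $\xi\in\Xi$. If $v$ satisfies \eqref{e:region}, choose $h=h_{r,a}\in\cH$ with $r$ nearest to $x/R$ and $a$ nearest to $\sigma$. Then $w_R(vh)\geq1/4$. Hence
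\[
M_\xi(\Lambda)\leq4\sum_{h\in\cH}W_{\Lambda h}([\xi-CD,\xi+CD]).
\]
Each $\Lambda h$ is $i$-regular and has the same covolume as $\Lambda$. The interval here is covered by $O(D/\Delta)$ intervals of length $\Delta$ inside $[-N_i,N_i]$. So $M_\xi(\Lambda)\ll\rho D\ll K^{-4}V$, and $M_\xi(\Lambda)\leq V$ because $K$ is large. As $\Lambda\notin\cC_{i+1}$, we conclude that
\begin{equation}\label{e:T}
T_\xi(\Lambda)\leq\rho\Delta K^{-2}\qquad\text{for all }\xi\in\Xi.
\end{equation}

\emph{Regularity at the next scale.} Let $I\subseteq[-N_{i+1},N_{i+1}]$ have length $\Delta/K$. Let $I^\pm$ be the concentric intervals of lengths $|I|\pm\Delta/K^2$. Let $\psi^\pm$ be the convolution of $\mathbf 1_{I^\pm}$ with the uniform probability density on the interval of length $\Delta/K^2$ centered at $0$. Then
\[
\psi^-\leq\mathbf 1_I\leq\psi^+,\qquad\int\psi^\pm=(1\pm K^{-1})|I|,\qquad|\widehat{\psi^\pm}(t)|\leq\min\Big\{\Delta,\frac{K^2}{\Delta t^2}\Big\}.
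\]
Write $W^\circ=W_\Lambda-\rho\,dq$. To show that $\Lambda$ is $(i+1)$-regular, it suffices to prove for $\psi=\psi^\pm$ that
\begin{equation}\label{e:goal}
\int\psi\,dW^\circ\ll c^{i+1}K^{-1}\rho|I|,
\end{equation}
with an absolute implied constant. The implied constants in the rest of this proof are absolute.

Choose $\xi\in\Xi$ nearest to the center of $I$, and put $\phi_\xi(q)=\phi((q-\xi)/D)$. Then $\psi=\phi_\xi\psi$. Split $\psi=\psi_1+\psi_2$, where $\hat\psi_1(t)=\hat\psi(t)\phi(K\Delta t)$.

The function $\chi=\phi_\xi\psi_1$ satisfies $\|\chi\|_1\ll|I|$ and $\|\chi'\|_1\ll|I|/(K\Delta)$. Divide $[\xi-2D,\xi+2D)$ into intervals $J$ of length $\Delta$, and let $\chi_J$ be the mean of $\chi$ on $J$. Since $\Lambda$ is $i$-regular,
\begin{align*}
\Big|\int\chi\,dW^\circ\Big|&\leq\sum_J\Big(|\chi_J|\,|W^\circ(J)|+W_\Lambda(J)\int_J|\chi'|\Big)\\
&\leq c^{i+1}K^{-1}\rho\|\chi\|_1+2\rho\Delta\|\chi'\|_1\ll c^{i+1}K^{-1}\rho|I|.
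\end{align*}

The function $\hat\psi_2$ is supported in $|t|\geq1/(K\Delta)=K^5/D$, and $|\hat\psi_2|\leq|\hat\psi|$. By Fourier inversion and \eqref{e:T},
\[
\Big|\int\phi_\xi\psi_2\,dW^\circ\Big|\leq T_\xi(\Lambda)+\rho\Delta\int_{|t|\geq K^5}|\hat\phi(t)|dt\ll\rho\Delta K^{-2}=K^{-1}\rho|I|.
\]
This proves \eqref{e:goal} and completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $\epsilon\in(0,1)$ and $b\geq2$, and let $A=1+1200/\epsilon$. For $R=2^l$ put $K=\lceil R^{\epsilon/600}\rceil$, so that $R^2\leq K^{A-1}$. Call $(d,N,\delta)$ admissible for $R$ if $N,\delta^{-1}\in\{1,2,4,8,\ldots\}$ and $\cE_d\leq R^{-\epsilon}$. This forces $N\leq R^2$ and $\delta\geq R^{-1}$, so there are $O(l^2)$ admissible triples.

For large $l$, Proposition \ref{p:equi} applies to each admissible triple and gives an exceptional set of measure $O(R^{-\epsilon/2})$. Since $\sum_l l^22^{-l\epsilon/2}<\infty$, the Borel--Cantelli lemma shows that almost every $\Lambda\in X(b)$ has the following property. For all large $l$ and all admissible $(d,N,\delta)$,
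\begin{equation}\label{e:positive}
W_\Lambda(I)>0\quad\text{for every interval }I\subseteq[-N,N]\text{ of length }\delta.
\end{equation}
Letting $b$ and $1/\epsilon$ run through the integers, we find that for almost every $g\in G$ the lattice $\Lambda=\Z^3g$ has this property for all these values of $\epsilon$. Fix such a $g$.

Let $N(k)$ and $\delta(k)$ be as in the theorem. Take $d=4$ in case \eqref{e:A} and $d=2$ in case \eqref{e:B}, and choose one of our values of $\epsilon$ with $\epsilon<1-\eta$. Given a large $k$, let $R$ be the largest power of two with $5\|g^{-1}\|R\leq k$, where $\|g^{-1}\|$ is the operator norm. Choose powers of two $N$ and $\delta$ with
\[
2N(k)\leq N<4N(k),\qquad\delta(k)/2<\delta\leq\delta(k).
\]
Then $\cE_d\ll_g k^{-2(1-\eta)}$, so $(d,N,\delta)$ is admissible for $R$ once $k$ is large.

For any $|\xi|\leq N(k)$, apply \eqref{e:positive} to $I=[\xi,\xi+\delta)$. We obtain a vector $v=ng$, with $n\in\Z^3$, such that $w_R(v)>0$ and $Q_0(v)\in I$. Its coordinates satisfy $R/2\leq x\leq2R$, $|\sigma|\leq1$ and $|q|\leq N\leq R^2$, so $\|v\|\leq5R$. Hence $\|n\|\leq k$ and $|Q_0^g(n)-\xi|\leq\delta(k)$, which proves \eqref{e:main}.
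\end{proof}

\end{document}
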